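\documentclass[10pt]{amsart}
\usepackage{amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb A}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\HH}{\mathcal H}
\newcommand{\CC}{\mathcal C}
\newcommand{\DD}{\mathcal D}
\newcommand{\av}[1]{\langle #1\rangle_s}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Radial symmetry of hyperelastic minimizers]{Radial symmetry of hyperelastic minimizers between annuli in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider homeomorphisms between annuli in $\R^n$ that are fixed on the outer boundary and may slide along the inner one. For a class of stored energies $\sum\phi(\sigma_i)+\Phi(\det F)$, with growth of order at least $n-1$ and arbitrary compressibility, we prove that there is a unique minimizer and that it is radial. This holds in every dimension and for every pair of annuli, and it covers the three-dimensional compressible neo-Hookean energy. For conformally thin targets we also treat Ogden and Mooney--Rivlin materials. On the punctured ball, the same argument shows that Ball's radial solution is the minimizer among all deformations that may cavitate at the centre. Finally, the weighted $p$-harmonic energy has the radial symmetry property for every radial weight exactly when $p\ge n-1$.
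\end{abstract}
\maketitle

\section{Introduction}

Geometric function theory and nonlinear elasticity share a basic problem: to find a homeomorphism of least energy between two given domains. The standard test case is a pair of annuli in $\R^n$, $n\ge2$,
\[
\A=A(r,R)=\{x: r<|x|<R\},\qquad \A^*=A(r_*,R_*),
\]
where $0<r<R$ and $0<r_*<R_*$. The problem is invariant under rotations, so one expects the minimizer to be a radial map $H(|x|)x/|x|$. But neither the admissible class nor the energies of elasticity are convex, and symmetry can fail \cite{IOan,KOp}.

We study the partially fixed boundary value problem of Koski and Onninen \cite{KOp,KOw}. Write $B_s=\{|x|<s\}$, $S_s=\partial B_s$, and
\[
\mu=R_*/R,\qquad \mu_0=r_*/r .
\]
Let $\HH$ be the class of orientation-preserving homeomorphisms of $\A$ onto $\A^*$ in $W^{1,1}(\A,\R^n)$ that extend continuously to $S_R$ with $h(x)=\mu x$ there. Such a map satisfies $|h(x)|\to r_*$ as $|x|\to r$, and nothing more is prescribed on $S_r$. Let $\HH_N$ be the subclass satisfying Lusin's condition (N). This condition prevents the creation of volume from null sets, and it gives the area formula $|h(E)|=\int_EJ_h$, where $J_h=\det Dh$; see \cite{HK}.

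The energy is
\begin{equation}\label{energy}
\E[h]=\int_\A W(Dh)\,dx,\qquad W(F)=\sum_{i=1}^n\phi(\sigma_i)+\Phi(\det F),
\end{equation}
where $\sigma_1\ge\dots\ge\sigma_n$ are the singular values of $F$, and $W(F)=\infty$ if $\det F\le0$. This is the form used by Ball \cite{Ba} for compressible cavitation. We assume throughout that $\phi,\Phi\in C^3(0,\infty)$ are nonnegative and that
\begin{enumerate}
\item[(H1)] $\phi'>0$, $\phi''>0$, and $s^{2-n}\phi'(s)$ and $s^2\phi''(s)$ are nondecreasing;
\item[(H2)] $\Phi$ is convex and $\Phi(d)\to\infty$ as $d\to0$.
\end{enumerate}
Condition (H1) holds for every positive combination of powers $s^p$ with $p\ge n-1$ and $p>1$. It implies that maps of finite energy lie in $W^{1,n-1}$. The main example is the three-dimensional neo-Hookean energy $|F|^2+\Phi(\det F)$, where $|F|$ is the Hilbert--Schmidt norm.

\begin{question}\label{q}
Is the infimum of $\E$ over $\HH_N$ equal to its infimum over the radial maps in $\HH_N$?
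\end{question}

Much is known in the plane. The method of free Lagrangians handles the Dirichlet energy \cite{AIM,IOan} and a class of neo-Hookean energies \cite{IOne}, even when both boundaries slide. With the outer boundary fixed, Koski and Onninen proved symmetry for the $p$-harmonic energy with $1\le p<2$ \cite{KOp}, and for the Dirichlet energy with any radial weight \cite{KOw}. Their argument rests on a lemma about closed curves. They observe that it fails for surfaces, and ask what happens in three dimensions \cite[Section 1.3]{KOp}.

In higher dimensions the conformal energy $\int|Dh|^n$ is studied in \cite{IOan}, and neo-Hookean energies are minimized within the radial class in \cite{KZ}. The work closest to ours is that of Sivaloganathan and Spector, who replace the image of each sphere by the round sphere enclosing the same volume. They obtain symmetry for incompressible materials \cite{SS2,SS3}, and for a class of compressible materials whose energy grows fast enough \cite{SS4}. Growth of order less than $n$ is an obstacle in the compressible case. For the three-dimensional neo-Hookean energy one would have to apply Jensen's inequality to $2j+d^2/j^2+\Phi(d)$, where $j$ and $d$ are the area and volume stretches, and this function is in general not convex.

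Our main result answers Question \ref{q} with no restriction on the dimension, the annuli or the compressibility.

\begin{theorem}\label{main}
Let $n\ge2$ and assume {\rm(H1)} and {\rm(H2)}. For every pair of annuli, $\E$ has exactly one minimizer in $\HH_N$. It is a radial $C^3$ diffeomorphism of $\overline\A$ onto $\overline{\A^*}$.
\end{theorem}

The same map therefore solves the problem in which both boundaries are fixed. Existence is part of the assertion. For the three-dimensional neo-Hookean energy the direct method meets a well-known lack of compactness \cite{BHMR}.

The proof attaches two radii to the image of each sphere. One is the volume radius of Sivaloganathan and Spector. The other is the mean radial component of $h$, which comes from averaging over rotations as in \cite{KOp}. We bound $W$ from below by a null Lagrangian whose coefficients are taken from a radial solution, in the spirit of the field theory of \cite{Si}. The new point is that the coefficients are evaluated at a level that depends on the competitor. This level is a running minimum formed from the larger of the two radii, much as in F.~Riesz's rising sun lemma, and it makes every error term have the right sign. For conformally thick targets we argue in the same way on the level sets of $|h|$.

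For thin targets the energy may also depend on the cofactor matrix.

\begin{theorem}\label{ogden}
Let $n=3$ and $R_*/r_*\le R/r$. Let $\Phi$ satisfy {\rm(H2)} and let
\[
W(F)=k_1\sum_i\sigma_i^p+k_2\sum_{i<j}(\sigma_i\sigma_j)^q+\Phi(\det F),\qquad k_1,k_2>0,\quad p\ge2,\quad 1<q\le p .
\]
Among the maps in $\HH_N$ that extend continuously to $S_r$ with $h(x)=\mu_0x$ there, the energy has exactly one minimizer, and it is radial.
\end{theorem}

The case $p=q=2$ is the compressible Mooney--Rivlin energy.

\subsection{Cavitation}
Whether Ball's radial cavitating solutions are global minimizers is the question, stated in \cite{SS1}, that motivates \cite{KOp}. For incompressible materials and a single cavity at the centre it was answered in \cite{SS2}. We know of no published answer for compressible materials in dimension three, even for a single cavity. Some restriction on the material or on the competitors is needed, since for many materials the energy can be lowered by opening filamentary voids \cite{JS}.

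Let $\mu>0$ and $m\ge0$. We denote by $\CC_\mu(m)$ the class of locally bounded maps $h\in W^{1,n-1}_{\rm loc}(\R^n,\R^n)$ such that $h(x)=\mu x$ outside $B_R$, $0<J_h\in L^1_{\rm loc}$, and
\begin{equation}\label{Det}
\tfrac1n\dv\big((\cof Dh)^Th\big)=J_h+m\,\delta_0
\end{equation}
in the sense of distributions. This is the usual description, going back to \cite{MS}, of a cavity of volume $m$ and arbitrary shape opened at the origin. Here the energy is integrated over $B_R$.

\begin{theorem}\label{cav}
Let $W$ be given by \eqref{energy}. Assume {\rm(H1)}, {\rm(H2)}, $\int_1^\infty\phi(s)s^{-n-1}ds<\infty$, and $\Phi(d)\to\infty$ as $d\to\infty$.
\begin{enumerate}[\rm(a)]
\item If $0\le m<\mu^n|B_R|$, then $\E$ has exactly one minimizer in $\CC_\mu(m)$, and it is radial.
\item There is $\mu_{\rm cr}>0$, depending only on $W$, with the following property. For each $\mu$, the energy has exactly one minimizer in $\bigcup_{m\ge0}\CC_\mu(m)$. It is $\mu x$ if $\mu\le\mu_{\rm cr}$, and it is the radial cavitating solution with stress-free cavity if $\mu>\mu_{\rm cr}$.
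\end{enumerate}
\end{theorem}

It follows that Ball's critical load $\mu_{\rm cr}$ is the exact threshold for opening one cavity at any point of any bounded domain (Section \ref{s:cav}). We do not treat several cavities, nor the best position of the cavity when $\mu>\mu_{\rm cr}$.

\subsection{The weighted $p$-harmonic energy}
Finally we return to the weights of \cite{KOw}. For $1\le p<\infty$ and a continuous $\lambda\colon[r,R]\to(0,\infty)$, put $\E_{\lambda,p}[h]=\int_\A\lambda(|x|)\,|Dh|^p\,dx$.

\begin{theorem}\label{weight}
Fix $n\ge2$ and a pair of annuli. The infimum of $\E_{\lambda,p}$ over $\HH$ equals its infimum over the radial maps in $\HH$ for every $\lambda$ if and only if $p\ge n-1$.
\end{theorem}

This contains the planar symmetry theorems with fixed outer boundary in \cite{KOp,KOw}, and it answers the three-dimensional question of \cite{KOp} for $p\ge2$. The unweighted case $p<n-1$ is not settled here. A related unweighted problem on the ball, with $p=2$ and the constraint $|h|\ge r_*$, was recently solved in \cite{DLLM}.

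\section{Analysis of the radial solutions}

Write $s=|x|$ and $\omega=x/s$. The differential of $h=H(s)\omega$ is
\[
Dh=vI+(t-v)\,\omega\otimes\omega,\qquad t=\dot H,\quad v=H/s .
\]
By scale invariance, the radial equilibrium equation reduces to a first order equation for $t$ as a function of $v$; compare \cite{Ba,St}. We prove the facts about it that we need.

Let $\Theta(t,v)$ be the mean value of $\phi''$ between $t$ and $v$, so that $\phi'(v)-\phi'(t)=(v-t)\Theta(t,v)$. Since $s^2\phi''(s)$ is nondecreasing, and the mean of $s^{-2}$ over $[x,y]$ is $1/(xy)$, we have
\begin{equation}\label{Theta}
\frac xy\,\phi''(x)\le\Theta(x,y)\le\frac yx\,\phi''(y),\qquad 0<x\le y .
\end{equation}
For $\beta>0$, let $T=T_\beta(v)$ solve
\begin{equation}\label{ode}
\phi''(T)\,T'+v^{n-1}\Phi''(d)\,d'=-(n-1)\,\Theta(T,v),\qquad d=Tv^{n-1},\qquad T(\beta)=\beta .
\end{equation}

\begin{lemma}\label{traj}
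The solution $T_\beta$ exists and is positive and strictly decreasing on $(0,\infty)$. The function $d$ is nondecreasing on $(0,\beta]$ and nonincreasing on $[\beta,\infty)$. For fixed $v$, the value $T_\beta(v)$ is continuous and increasing in $\beta$.
\end{lemma}

\begin{proof}
Solving \eqref{ode} for $T'$ gives
\[
T'=-(n-1)\frac{\Theta(T,v)+Tv^{2n-3}\Phi''(d)}{\phi''(T)+v^{2n-2}\Phi''(d)} .
\]
The right side is negative and $C^1$ in the open quadrant. Hence $T>\beta$ for $v<\beta$, and $T<\beta$ for $v>\beta$. Solving for $d'$ instead gives
\[
\big(v^{1-n}\phi''(T)+v^{n-1}\Phi''(d)\big)\,d'=(n-1)\Big(\frac Tv\phi''(T)-\Theta(T,v)\Big),
\]
so \eqref{Theta} yields the monotonicity of $d$.

For $v<\beta$ we now have $\beta<T\le\beta^nv^{1-n}$, so the solution continues to all of $(0,\beta]$. For $v>\beta$, equation \eqref{ode} and $T'<0$ give
\begin{equation}\label{lower}
\frac{d}{dv}\Phi'(d)\ge-(n-1)v^{1-n}\Theta(T,v),
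\end{equation}
and $\Theta(T,v)\le\phi'(v)/(v-\beta)$. Thus $\Phi'(d)$ stays bounded below on bounded intervals. Since $\Phi'(0+)=-\infty$, the solution cannot reach zero at a finite $v$. The last assertion holds because solutions depend continuously on their data and do not cross.
\end{proof}

Let $h_\beta=H(s)\omega$ be the radial map determined, for $s\le R$, by
\begin{equation}\label{H}
\dot H=T_\beta(H/s),\qquad H(R)=\mu R .
\end{equation}
Equivalently, $s\dot v=T_\beta(v)-v$ and $v(R)=\mu$. Note that $h_\mu(x)=\mu x$.

\begin{lemma}\label{shoot}
For every pair of annuli there is $\beta$ such that $H(r)=r_*$, and either $\beta\le\mu\le\mu_0$ or $\mu_0<\mu<\beta$. Moreover, for every $r_*\in(0,\mu R)$ there is $\beta<\mu$ such that $H(0+)=r_*$.
\end{lemma}

\begin{proof}
If $\mu_0=\mu$, take $\beta=\mu$. Otherwise we need
\[
\log\frac Rr=\int_\mu^{\mu_0}\frac{dv}{v-T_\beta(v)},
\]
with $\beta\in(0,\mu)$ if $\mu_0>\mu$, and with $\beta\in(\mu,\infty)$ if $\mu_0<\mu$. The integral is continuous in $\beta$. It tends to $\infty$ as $\beta\to\mu$, by Fatou's lemma, because $v-T_\mu(v)=O(|v-\mu|)$. In the first case $0<T_\beta\le\beta$, so as $\beta\to0$ the integral tends to $\log(\mu_0/\mu)<\log(R/r)$. In the second case $T_\beta\ge\beta$, so it tends to $0$ as $\beta\to\infty$. The intermediate value theorem applies in both cases.

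If $\beta<\mu$, then $v\to\infty$ as $s\to0$, and
\[
\log\frac{\mu R}{H(0+)}=\int_\mu^\infty\frac{T_\beta(v)\,dv}{v\,(v-T_\beta(v))} .
\]
This integral is finite and continuous in $\beta$. It tends to $0$ as $\beta\to0$ and to $\infty$ as $\beta\to\mu$.
\end{proof}

\section{Free Lagrangians}

\subsection{The coefficients}
Fix $\beta$. With $T=T_\beta(v)$ and $d=Tv^{n-1}$, define functions of $v$ by
\[
\begin{array}{llll}
a=\phi'(T),\ &\kappa=v^{2-n}\big(\phi'(v)-\phi'(T)\big),\ &b=\Phi'(d)&\text{for }v\ge\beta,\\[3pt]
a=\phi'(v),&\kappa=\phi'(T)-\phi'(v),&b=\Phi'(d)+\kappa v^{1-n}\ &\text{for }v\le\beta .
\end{array}
\]
Then $a>0$, $\kappa\ge0$ and $\kappa(\beta)=0$. In both ranges put
\[
w=\phi(T)+(n-1)\phi(v)+\Phi(d),\qquad c=w-a\big(T+(n-1)v\big)-b\,d .
\]
The null Lagrangian
\[
L_v(F)=c(v)+a(v)\tr F+b(v)\det F
\]
agrees with $W$ at $F=vI+(T-v)\,\omega\otimes\omega$.

\begin{lemma}\label{coef}
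On each of the intervals $(0,\beta]$ and $[\beta,\infty)$ we have
\begin{equation}\label{id}
c'+nv\,a'+v^nb'=0 .
\end{equation}
On $[\beta,\infty)$ we have $a'\le0$ and $b'\le0$. On $(0,\beta]$ we have $a'\ge0$ and $c'\ge0$.
\end{lemma}

\begin{proof}
Let $v\ge\beta$. The signs follow from Lemma \ref{traj}. Differentiation gives
\[
c'=(n-1)(v-T)\Theta-a'\big(T+(n-1)v\big)-b'd .
\]
Equation \eqref{ode} says that $(n-1)\Theta=-a'-v^{n-1}b'$, and substituting this gives \eqref{id}.

Let $v\le\beta$. Now $a'=\phi''(v)$ and
\[
c=\big[\phi(T)-T\phi'(T)\big]+(n-1)\big[\phi(v)-v\phi'(v)\big]+\big[\Phi(d)-d\,\Phi'(d)\big].
\]
Using \eqref{ode} we find
\[
c'=(n-1)\big(T\Theta-v\phi''(v)\big),\qquad v^nb'=-(n-1)T\Theta-v\phi''(v).
\]
This gives \eqref{id}, and $c'\ge0$ by \eqref{Theta}.
\end{proof}

Put $G(v)=c+nva+v^nb$. By \eqref{id}, $G'=n(a+v^{n-1}b)$. Along $h_\beta$ the derivative of $|B_s|G(v(s))$ is therefore $|S_s|\big(G+\frac1nG'\,(T-v)\big)=|S_s|\,w$. Hence
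\begin{equation}\label{radE}
\int_{A(s,R)}W(Dh_\beta)\,dx=|B_R|\,G(\mu)-|B_s|\,G(v(s)).
\end{equation}
We also have
\begin{equation}\label{end}
c(v)+n\mu\,a(v)+\mu^nb(v)\ge G(\mu)\qquad\text{for $v$ between $\beta$ and $\mu$.}
\end{equation}
Indeed, equality holds at $v=\mu$, and by Lemma \ref{coef} the derivative of the left side is
\[
\begin{array}{ll}
na'(\mu-v)+b'(\mu^n-v^n)\le0&\text{if }\beta\le v\le\mu,\\[3pt]
c'\big(1-(\mu/v)^n\big)+n\mu a'\big(1-(\mu/v)^{n-1}\big)\ge0\quad&\text{if }\mu\le v\le\beta .
\end{array}
\]

\subsection{Pointwise estimates}
Define $N(F)>0$ by
\[
N(F)^{n-1}=\frac1{n-1}\sum_{i=1}^{n-1}\sigma_i^{\,n-1}.
\]

\begin{lemma}\label{point}
Let $\det F>0$ and $t,v>0$. Put $\Sigma=\sum_i\phi(\sigma_i)-\phi(t)-(n-1)\phi(v)$.
\begin{enumerate}[\rm(i)]
\item If $t\le v$, then
\[
\Sigma\ge\phi'(t)\big(\tr F-t-(n-1)v\big)+\frac{\phi'(v)-\phi'(t)}{v^{n-2}}\big(N(F)^{n-1}-v^{n-1}\big).
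\]
Equality holds exactly when $F$ is symmetric with eigenvalues $v,\dots,v,t$.
\item If $t\ge v$ and $|e|=1$, then
\[
\Sigma\ge\phi'(v)\big(\tr F-t-(n-1)v\big)+\big(\phi'(t)-\phi'(v)\big)\big(|F^Te|-t\big).
\]
Equality holds exactly when $F=vI+(t-v)\,e\otimes e$.
\end{enumerate}
\end{lemma}

\begin{proof}
Recall that $\sum\sigma_i\ge\tr F$, with equality exactly when $F$ is symmetric and positive.

(i) The expression $\phi(\sigma)-\phi'(t)\sigma$ is a strictly convex function of $\sigma^{n-1}$. Indeed, its derivative in that variable is $(\phi'(\sigma)-\phi'(t))/((n-1)\sigma^{n-2})$, which is strictly increasing by (H1). Taking the tangent at $v^{n-1}$ we get
\[
\phi(\sigma_i)\ge\phi(v)+\phi'(t)(\sigma_i-v)+\frac{\phi'(v)-\phi'(t)}{(n-1)v^{n-2}}\big(\sigma_i^{n-1}-v^{n-1}\big).
\]
Sum over $i<n$ and add $\phi(\sigma_n)\ge\phi(t)+\phi'(t)(\sigma_n-t)$.

(ii) Bound $\phi(\sigma_1)$ by the tangent of $\phi$ at $t$, and the other terms by the tangent at $v$. Then use $\sigma_1\ge|F^Te|$.

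The equality cases follow from strict convexity.
\end{proof}

Take $t=T(v)$ and add the inequality $\Phi(\det F)\ge\Phi(d)+\Phi'(d)(\det F-d)$. This gives
\begin{align}
W(F)&\ge L_v(F)+\kappa(v)\big(N(F)^{n-1}-v^{n-1}\big)&&\text{for }v\ge\beta,\label{thin}\\
W(F)&\ge L_v(F)+\kappa(v)\big(|F^Te|-v^{1-n}\det F\big)&&\text{for }v\le\beta.\label{thick}
\end{align}
Equality in either one forces equality in the corresponding part of Lemma \ref{point}.

\subsection{Two radii}
In this subsection $r=0$ is allowed. Let $h\in W^{1,n-1}(\A,\R^n)$ have trace $\mu x$ on $S_R$. We write $\av{\cdot}$ for the mean over $S_s$. The tangential divergence and the tangential Jacobian are
\[
\dv_Sh=\dv h-\omega\cdot Dh\,\omega,\qquad J_Sh=|(\cof Dh)\,\omega| .
\]
They satisfy
\begin{equation}\label{tang}
\dv_Sh\le\sum_{i<n}\sigma_i\le(n-1)N(Dh),\qquad J_Sh\le\prod_{i<n}\sigma_i\le N(Dh)^{n-1}.
\end{equation}
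We use two absolutely continuous functions, the second of them when $J_h\in L^1$:
\[
X(s)=n\mu|B_R|-\int_{A(s,R)}\dv h\,dx,\qquad V(s)=\mu^n|B_R|-\int_{A(s,R)}J_h\,dx .
\]
The divergence theorem, on $A(s,R)$ and on $S_s$, gives for almost every $s$
\begin{equation}\label{alpha}
\alpha(s):=\frac{X(s)}{n|B_s|}=\frac{\av{h\cdot\omega}}s=\frac{\av{\dv_Sh}}{n-1}.
\end{equation}
In particular,
\begin{equation}\label{inner}
X(r)\le n\mu_0|B_r|\qquad\text{if }h\in\HH .
\end{equation}

\begin{lemma}\label{iso}
If $h\in\HH\cap W^{1,n-1}$, then the set $U_s=\overline{B_{r_*}}\cup h(A(r,s))$ satisfies $|U_s|\le|B_s|\,\av{J_Sh}^{n/(n-1)}$ for almost every $s$. If $h\in\HH_N$ has finite energy, or if $h\in\CC_\mu(m)$, then $V>0$ on $(r,R]$ and
\begin{equation}\label{nu}
\nu(s):=\Big(\frac{V(s)}{|B_s|}\Big)^{1/n}\le\av{J_Sh}^{1/(n-1)}\qquad\text{for almost every }s .
\end{equation}
\end{lemma}

\begin{proof}
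For a smooth map $g\colon S_s\to\R^n$, the function $y\mapsto\deg(g,y)$ is integer valued and has total variation at most $\int_{S_s}J_Sg$. The sharp Sobolev inequality in $BV$ therefore gives the classical isoperimetric inequality
\begin{equation}\label{deg}
\int_{\R^n}|\deg(g,y)|\,dy\le|B_s|\,\av{J_Sg}^{n/(n-1)} .
\end{equation}
Also $\int\deg(g,y)\,dy=\frac1n\int_{S_s}g\cdot(\cof Dg)\omega$, where $(\cof Dg)\omega$ involves only tangential derivatives.

For almost every $s$, the restriction of $h$ to $S_s$ lies in $W^{1,n-1}$. Mollify it on the sphere to obtain smooth maps $g_j$. Then $(\cof Dg_j)\omega\to(\cof Dh)\omega$ in $L^1(S_s)$.

If $h\in\HH$, then $g_j\to h$ uniformly. The set $U_s$ is the bounded component of $\R^n\setminus h(S_s)$, so $|\deg(g_j,\cdot)|\to1$ pointwise on $U_s$ by the Jordan--Brouwer theorem. Fatou's lemma and \eqref{deg} give the first claim. If $h\in\HH_N$, the area formula shows that $V(s)=|U_s|$, and \eqref{nu} follows.

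If $h\in\CC_\mu(m)$, test \eqref{Det} with radial functions. This gives
\[
V(s)=m+\int_{B_s}J_h=\frac1n\int_{S_s}h\cdot(\cof Dh)\omega\qquad\text{for almost every }s .
\]
Along a subsequence $g_j\to h$ boundedly almost everywhere, so \eqref{nu} again follows from \eqref{deg}.
\end{proof}

Put $\rho=\max\{\alpha,\nu\}$. Then $\rho(R)=\mu$, and \eqref{tang}, \eqref{alpha} and \eqref{nu} give
\begin{equation}\label{rho}
\rho(s)\le\max\Big\{\frac{\av{\dv_Sh}}{n-1},\ \av{J_Sh}^{\frac1{n-1}}\Big\}\le\av{N(Dh)^{n-1}}^{\frac1{n-1}} .
\end{equation}

\subsection{The level function}
Let $\beta\le\mu\le K$, and let $h$ have finite energy and belong to $\HH_N$ or to $\CC_\mu(m)$. Define
\begin{equation}\label{tau}
\tau(s)=\max\Big\{\beta,\ \min\big\{K,\ \inf_{(r,s]}\rho\big\}\Big\}.
\end{equation}
This function is nonincreasing and locally absolutely continuous on $(r,R]$, and $\beta\le\tau(R)\le\mu$. Since $\rho$ is continuous,
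\begin{equation}\label{tauprop}
\tau\le\rho\ \text{ wherever }\tau>\beta,\qquad\quad\dot\tau=0\ \text{ wherever }\tau\ne\rho .
\end{equation}
Let $\DD_K(x)\ge0$ be the difference between the two sides of \eqref{thin} for $F=Dh(x)$ and $v=\tau(|x|)$. Put
\[
\Psi(s)=c(\tau(s))\,|B_s|+a(\tau(s))\,X(s)+b(\tau(s))\,V(s).
\]

\begin{lemma}\label{key}
We have $\displaystyle\E[h]\ge\int_\A\DD_K\,dx+|B_R|\,G(\mu)-\Psi(r+)$.
\end{lemma}

\begin{proof}
By \eqref{rho}, \eqref{tauprop} and $\kappa(\beta)=0$, the term $\kappa(\tau)\big(N(Dh)^{n-1}-\tau^{n-1}\big)$ has nonnegative mean on almost every sphere. Hence
\[
\int_{S_s}\big(W(Dh)-\DD_K\big)\ge c(\tau)|S_s|+a(\tau)\dot X+b(\tau)\dot V .
\]
By \eqref{id}, the right side equals
\[
\dot\Psi-\dot\tau\,|B_s|\,\Big[n\,a'(\tau)(\alpha-\tau)+b'(\tau)(\nu^n-\tau^n)\Big].
\]
Where $\dot\tau\ne0$ we have $\dot\tau<0$ and $\tau=\max\{\alpha,\nu\}$. The bracket is then nonnegative, because $a',b'\le0$. So the right side is at least $\dot\Psi$ almost everywhere. Integrate over $(r,R)$, and note that $\Psi(R)\ge|B_R|G(\mu)$ by \eqref{end}.
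\end{proof}

The next lemma identifies the case of equality.

\begin{lemma}\label{rigid}
Let $h\in W^{1,n-1}(\A,\R^n)$ have trace $\mu x$ on $S_R$, and let $\tau\colon(r,R]\to[\beta,\infty)$ be continuous. Suppose that $Dh(x)$ is almost everywhere symmetric with eigenvalues $\tau,\dots,\tau,T(\tau)$, where $\tau=\tau(|x|)$. Suppose also that, for almost every $s$ with $\tau(s)>\beta$, the middle term of \eqref{rho} is at least $\tau(s)$. Then $h=h_\beta$.
\end{lemma}

\begin{proof}
Write $Dh=\tau I+(T(\tau)-\tau)\,\xi\otimes\xi$ with $|\xi|=1$. Where $\tau=\beta$ we may take $\xi=\omega$. Where $\tau>\beta$ we have $T(\tau)<\tau$. There $\dv_Sh\le(n-1)\tau$ and $J_Sh\le\tau^{n-1}$, and both inequalities are strict unless $\xi=\pm\omega$. By hypothesis one of them is an equality in the mean, so $\xi=\pm\omega$ almost everywhere.

Thus $\partial_sh=T(\tau(s))\,\omega$. Integrating from $S_R$ shows that $h=H(s)\omega$. Then $H/s=\tau$ and $\dot H=T(H/s)$, which is \eqref{H}.
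\end{proof}

\section{Proof of Theorem \ref{main}}

Choose $\beta$ by Lemma \ref{shoot}. Since $\dot H>0$, the map $h_\beta$ is a $C^3$ diffeomorphism between the closed annuli. By \eqref{radE},
\[
\E[h_\beta]=|B_R|\,G(\mu)-|B_r|\,G(\mu_0).
\]
Let $h\in\HH_N$ have finite energy. We show that $\E[h]\ge\E[h_\beta]$, with equality only if $h=h_\beta$.

\medskip\noindent\textbf{Case 1.} Assume that $R_*/r_*\le R/r$, so that $\beta\le\mu\le\mu_0$.

\smallskip
Apply Lemma \ref{key} with $K=\mu_0$. We have $V(r)=|B_{r_*}|=\mu_0^n|B_r|$. Together with \eqref{inner}, this gives $\rho(r)=\mu_0$ and $\tau(r+)=\mu_0$. Since $a>0$, it also gives $\Psi(r+)\le|B_r|G(\mu_0)$. Therefore
\[
\E[h]\ge\E[h_\beta]+\int_\A\DD_K\,dx .
\]
If $\E[h]=\E[h_\beta]$, then $\DD_K=0$ almost everywhere. By Lemma \ref{point}(i), \eqref{rho} and \eqref{tauprop}, the hypotheses of Lemma \ref{rigid} hold. Hence $h=h_\beta$.

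\medskip\noindent\textbf{Case 2.} Assume that $R_*/r_*>R/r$, so that $\mu_0<\mu<\beta$.

\smallskip
We replace the spheres by the level sets of $u=|h|$. Extend $u$ by $r_*$ inside the annulus and by $R_*$ outside it. The extension is continuous and belongs to $W^{1,1}_{\rm loc}(\R^n)$.

Since $J_h>0$ almost everywhere, the area formula shows that $\A\cap u^{-1}(Z)$ is a null set for every null set $Z\subset\R$. So for each $g\in L^1(\A)$ the integral of $g$ over $\A\cap\{u>y\}$ is absolutely continuous in $y$. For $r_*\le y\le R_*$ put
\[
M(y)=|B_R|-|\A\cap\{u>y\}|,\qquad Q(y)=n\mu|B_R|-\int_{\A\cap\{u>y\}}\dv h\,dx .
\]
Let $P(y)$ be the perimeter of the set $\{u<y\}$, whose volume is $M(y)$ for $r_*<y<R_*$. For bounded Borel functions $\eta$, the coarea and area formulas give
\begin{equation}\label{coarea}
\int_\A\eta(u)|\nabla u|\,dx=\int_{r_*}^{R_*}\eta P\,dy,\qquad\int_\A\eta(u)J_h\,dx=\int_{r_*}^{R_*}\eta\,|S_y|\,dy .
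\end{equation}
Define the positive, absolutely continuous function $\varrho$ by
\[
\varrho(y)^{n-1}=\max\bigg\{\Big(\frac{M(y)}{|B_y|}\Big)^{\frac{n-1}n},\ \frac{Q(y)}{n|B_y|}\bigg\}.
\]

\noindent\textbf{Claim.} $P(y)\ge|S_y|\,\varrho(y)^{n-1}$ for almost every $y$.

\smallskip
For the first entry of the maximum, this is the isoperimetric inequality. For the second, let $0\le\eta\in C_c^\infty(r_*,R_*)$ and $\zeta(y)=\int_{r_*}^y\eta$. The field $\zeta(u)h$ vanishes near $S_r$. By Fubini's theorem, the divergence theorem and \eqref{coarea},
\[
\int\eta Q\,dy=\zeta(R_*)\,n\mu|B_R|-\int_\A\zeta(u)\dv h\,dx=\int_\A\eta(u)\,\nabla u\cdot h\,dx\le\int\eta\,yP\,dy .
\]
So $Q\le yP$ almost everywhere. Since $n|B_y|=y|S_y|$, the claim follows.

\smallskip
We have $\varrho(R_*)=1/\mu$. Also $M(r_*)=|B_r|$ and $Q(r_*)=X(r)\le n\mu_0|B_r|$, so $\varrho(r_*)=1/\mu_0$. The level function is now
\[
\tau(y)=\min\Big\{\beta,\ \max_{[r_*,y]}\frac1\varrho\Big\}.
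\]
It is nondecreasing and absolutely continuous, with $\tau(r_*)=\mu_0$ and $\mu\le\tau(R_*)\le\beta$. Moreover, $\tau\ge1/\varrho$ wherever $\tau<\beta$, and $\dot\tau=0$ wherever $\tau\ne1/\varrho$.

Apply \eqref{thick} with $F=Dh(x)$, $v=\tau(u(x))$ and $e=h/|h|$, so that $F^Te=\nabla u$. Let $\DD(x)\ge0$ be the difference between its two sides. Integrating and using \eqref{coarea}, we obtain
\[
\E[h]-\int_\A\DD\,dx=\int_{r_*}^{R_*}\Big(c(\tau)\dot M+a(\tau)\dot Q+b(\tau)|S_y|+\kappa(\tau)\big(P-\tau^{1-n}|S_y|\big)\Big)\,dy .
\]
The last term is nonnegative by the claim. Put $\Psi=c(\tau)M+a(\tau)Q+b(\tau)|B_y|$. By \eqref{id}, the first three terms add up to
\[
\dot\Psi-\dot\tau\Big[c'(\tau)\big(M-\tau^{-n}|B_y|\big)+a'(\tau)\big(Q-n\tau^{1-n}|B_y|\big)\Big].
\]
Where $\dot\tau\ne0$ we have $\dot\tau>0$ and $\varrho=1/\tau$. The bracket is then nonpositive, because $a',c'\ge0$. Finally, $\Psi(R_*)\ge|B_R|G(\mu)$ by \eqref{end}, and $\Psi(r_*)\le|B_r|G(\mu_0)$ because $a>0$. Therefore
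\[
\E[h]\ge\E[h_\beta]+\int_\A\DD\,dx .
\]

Suppose that $\E[h]=\E[h_\beta]$. By Lemma \ref{point}(ii),
\begin{equation}\label{eqthick}
Dh=\tau I+\big(T(\tau)-\tau\big)\,e\otimes e\quad\text{a.e.},\qquad\tau=\tau(|h|)\in[\mu_0,\beta].
\end{equation}
Thus $Dh$ is bounded and $Dh\ge\mu_0I$, so $h$ is locally bi-Lipschitz. Its inverse $f$ satisfies $Df(z)\,z=z/T(\tau(|z|))$ almost everywhere, and $f(z)=z/\mu$ on $S_{R_*}$. Integration along rays shows that $f$ is radial. Hence $h$ is radial, and \eqref{eqthick} reduces to \eqref{H}. So $h=h_\beta$. \qed

\section{Proof of Theorem \ref{ogden}}

Put $\phi(s)=k_1s^p$ and $\psi(s)=k_2s^q$. We follow Case 1, this time with two level functions.

\medskip\noindent\emph{The radial solution.} For $v\ge\beta$ put $a=\phi'(T)$, $g=\psi'(Tv)$ and $b=\Phi'(Tv^2)$. Let $\Theta_\psi$ be the mean of $\psi''$ between $Tv$ and $v^2$. Equation \eqref{ode} is replaced by
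\begin{equation}\label{ode2}
a'+2vg'+v^2b'=-2\Theta(T,v)-2v^2\Theta_\psi,\qquad T(\beta)=\beta .
\end{equation}
Let $\theta=T/v$, and let $I_\gamma$ be the mean of $s^{\gamma-2}$ between $1$ and $1/\theta$. Then $\Theta=\phi''(T)I_p$ and $\Theta_\psi=\psi''(Tv)I_q$. Equation \eqref{ode2} says that $-T'$ is the weighted mean of
\[
2I_p,\quad I_q+\theta,\quad2\theta\qquad\text{with weights}\qquad\phi''(T),\quad2v^2\psi''(Tv),\quad v^4\Phi''(Tv^2).
\]
So $T'<0$ and $\theta\le1$. Hence $\theta=I_0\le I_q\le I_p$, and $2\theta\le-T'\le2I_p$. It follows that $T$, $Tv$ and $Tv^2$ are nonincreasing, and
\begin{equation}\label{signs}
a'\le0,\qquad g'\le0,\qquad b'\le0,\qquad\delta:=(v-T)(2\Theta+a')\ge0 .
\end{equation}
As in Lemma \ref{traj}, \eqref{ode2} bounds $b$ from below on bounded intervals, so $T$ exists and is positive on $[\beta,\infty)$. The proof of Lemma \ref{shoot} then gives $\beta\le\mu$ for which the map $h_\beta$ of \eqref{H} is admissible.

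\medskip\noindent\emph{The pointwise estimate.} With $d=Tv^2$, put
\begin{align*}
c_1&=\phi(T)+2\phi(v)-a\,(T+2v)-\textstyle\int_\beta^v\delta,\\
c_2&=\psi(v^2)+2\psi(Tv)+\Phi(d)-g\,(v^2+2Tv)-b\,d+\textstyle\int_\beta^v\delta .
\end{align*}
Differentiation and \eqref{ode2} give
\begin{equation}\label{id2}
c_1'=-3va',\qquad c_2'=-3v^2g'-v^3b' .
\end{equation}
Let $\kappa=(\phi'(v)-a)/v$ and $\kappa_2=\psi'(v^2)-g$. Both are nonnegative and vanish at $\beta$.

Take $v_1\ge v_2\ge\beta$. Apply Lemma \ref{point}(i) at $(T(v_1),v_1)$. With $v=v_2$, bound $\psi(\sigma_1\sigma_2)$ by the tangent of $\psi$ at $v^2$, bound $\psi(\sigma_1\sigma_3)$ and $\psi(\sigma_2\sigma_3)$ by the tangent at $Tv$, and bound $\Phi$ by its tangent at $d$. Since $\tr\cof F\le\sum_{i<j}\sigma_i\sigma_j$ and $\int_{v_2}^{v_1}\delta\ge0$, we obtain
\begin{equation}\label{point2}
\begin{split}
W(F)\ge{}&c_1(v_1)+a(v_1)\tr F+\kappa(v_1)\big(N(F)^2-v_1^2\big)\\
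&+c_2(v_2)+g(v_2)\tr\cof F+b(v_2)\det F+\kappa_2(v_2)\big(\sigma_1\sigma_2-v_2^2\big).
\end{split}
\end{equation}

\medskip\noindent\emph{The integration.} Let $h$ be admissible with finite energy. Extend it by $\mu_0x$ inside and by $\mu x$ outside, to obtain a map in $W^{1,2}_{\rm loc}(\R^3,\R^3)$. The Piola identity gives, for almost every $s$,
\[
Y(s):=\int_{B_s}\tr\cof Dh\,dx=\int_{S_s}x\cdot(\cof Dh)\omega\le3|B_s|\,\av{J_Sh}.
\]
At $s=R$ the triple $(X,Y,V)$ equals $(3\mu,3\mu^2,\mu^3)|B_R|$, and at $s=r$ it equals $(3\mu_0,3\mu_0^2,\mu_0^3)|B_r|$. Put
\[
\rho_2=\max\Big\{\nu^2,\frac Y{3|B_s|}\Big\}^{1/2},\qquad\rho_1=\max\{\alpha,\rho_2\}.
\]
Then $\rho_2^2\le\av{J_Sh}\le\av{\sigma_1\sigma_2}$, and $\rho_1$ satisfies \eqref{rho}. Define $\tau_1\ge\tau_2$ from $\rho_1$ and $\rho_2$ by \eqref{tau}, with $K=\mu_0$, and apply \eqref{point2} with $v_i=\tau_i(|x|)$. The terms containing $\kappa$ and $\kappa_2$ have nonnegative means on almost every sphere. Put
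\[
\Psi=\big(c_1(\tau_1)+c_2(\tau_2)\big)|B_s|+a(\tau_1)X+g(\tau_2)Y+b(\tau_2)V .
\]
By \eqref{id2}, the integral over $S_s$ of the remaining terms equals
\[
\dot\Psi-\dot\tau_1\,a'(\tau_1)\big(X-3\tau_1|B_s|\big)-\dot\tau_2\Big[g'(\tau_2)\big(Y-3\tau_2^2|B_s|\big)+b'(\tau_2)\big(V-\tau_2^3|B_s|\big)\Big].
\]
This is at least $\dot\Psi$, by \eqref{signs} and \eqref{tauprop}. So $\E[h]\ge\Psi(R)-\Psi(r)$.

The value $\Psi(r)$ does not depend on $h$. By \eqref{signs} and \eqref{id2}, the functions $c_1+3\mu a$ and $c_2+3\mu^2g+\mu^3b$ are nonincreasing on $[\beta,\mu]$. Hence $\Psi(R)$ is smallest when $\tau_1(R)=\tau_2(R)=\mu$. For $h=h_\beta$ we have $\tau_1=\tau_2=H/s$, and every estimate above is an equality. Therefore $\E[h]\ge\E[h_\beta]$.

If the energies are equal, then equality holds almost everywhere in Lemma \ref{point}(i) with $v=\tau_1$. The proof of Lemma \ref{rigid} applies unchanged and gives $h=h_\beta$. \qed

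\section{Proof of Theorem \ref{cav}}\label{s:cav}

We return to the energy \eqref{energy}, with $r=0$. Let $v\ge\beta$. If $T\ge v/2$, then $\Theta(T,v)\le2\phi''(v)$ by \eqref{Theta}. If $T<v/2$, then $\Theta(T,v)\le2\phi'(v)/v$. Convexity gives $\phi'(v)\le\phi(2v)/v$, and then \eqref{Theta} gives $\phi''(v)\le2\phi'(2v)/v\le\phi(4v)/v^2$. In both cases $\Theta(T,v)\le2\phi(4v)/v^2$. By \eqref{lower} and Lemma \ref{coef},
\begin{equation}\label{tail}
0\le-b'(v)\le2(n-1)\,\phi(4v)\,v^{-n-1}\qquad(v\ge\beta).
\end{equation}
The right side is integrable at infinity, so $b(v)$ has a finite limit $\Pi(\beta)$ as $v\to\infty$. The radial Cauchy stress of $h_\beta$ is $v^{1-n}a+b$, and $0<a\le\phi'(\beta)$. Thus $\Pi(\beta)$ is the stress on the cavity wall.

\medskip\noindent\textbf{Claim.} If $0<\beta\le\mu$ and $h\in\CC_\mu(m)$, then
\begin{equation}\label{cavineq}
\E[h]+\Pi(\beta)\,m\ge|B_R|\,G(\mu),
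\end{equation}
with equality if and only if $h=h_\beta$.

\smallskip
We may assume that $\E[h]<\infty$. Apply Lemma \ref{key} with any $K\ge\mu$. As $s\to0$ we have $X(s)\to0$ and $V(s)\to m$. If $m>0$, then $\rho(s)\to\infty$, so $\tau(0+)=K$. Hence $\Psi(0+)=b(K)m$, whether or not $m=0$, and
\[
\E[h]+b(K)\,m-|B_R|\,G(\mu)\ge\int_{B_R}\DD_K\,dx .
\]
Letting $K\to\infty$ proves \eqref{cavineq}.

Suppose that equality holds. Then $\int\DD_K\to0$. For each $s>0$, the level \eqref{tau} equals $\tau_\infty(s)=\max\{\beta,\inf_{(0,s]}\rho\}$ once $K$ is large. By Fatou's lemma, equality holds almost everywhere in \eqref{thin} with $v=\tau_\infty(|x|)$. Lemmas \ref{point}(i) and \ref{rigid} give $h=h_\beta$.

Conversely, $h_\beta$ is bounded on $B_R$ and $|Dh_\beta|\le C/|x|$ there. So $h_\beta\in\CC_\mu(m)$, where $m$ is the volume of the ball of radius $H(0+)$. If $\beta=\mu$, then $m=0$ and $G(\mu)=W(\mu I)$, so equality holds. If $\beta<\mu$, then $G(v)/v^n\to\Pi(\beta)$ by l'H\^opital's rule. Hence $|B_s|G(v(s))\to m\,\Pi(\beta)$ as $s\to0$, and equality follows from \eqref{radE}. The claim is proved.

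\medskip
By Lemma \ref{shoot}, every $m\in[0,\mu^n|B_R|)$ is the cavity volume of some $h_\beta$ with $\beta\le\mu$. Part (a) follows from the claim.

For (b), note that $\Phi'(T_\beta(v)v^{n-1})$ is continuous and nondecreasing in $\beta$. By \eqref{tail} it converges to $\Pi(\beta)$ locally uniformly in $\beta$. So $\Pi$ is continuous and nondecreasing, and
\[
\Phi'(\beta^n)-2(n-1)\int_\beta^\infty\phi(4v)\,v^{-n-1}dv\le\Pi(\beta)\le\Phi'(\beta^n).
\]
Hence $\Pi$ is negative for small $\beta$ and positive for large $\beta$. Let $\mu_{\rm cr}$ be a zero of $\Pi$.

If $\mu>\mu_{\rm cr}$, apply the claim with $\beta=\mu_{\rm cr}$. It shows that $h_\beta$, whose cavity is stress free, is the unique minimizer. If $\mu\le\mu_{\rm cr}$, apply it with $\beta=\mu$. Since $\Pi(\mu)\le0$, we get $\E[h]\ge|B_R|W(\mu I)$, with equality only for $h=\mu x$. \qed

\medskip
The statement about general domains is a consequence. Let $h=\mu x$ outside a bounded domain $\Omega$, and let $h$ open one cavity at $x_0\in\Omega$. If $\mu\le\mu_{\rm cr}$, apply (b) to $h(x+x_0)-\mu x_0$ on a large ball. This gives $\int_\Omega W(Dh)\ge|\Omega|\,W(\mu I)$. If $\mu>\mu_{\rm cr}$, inserting the radial solution into a small ball about $x_0$ strictly lowers the energy of $\mu x$.

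\section{Proof of Theorem \ref{weight}}

\noindent\textbf{Case 1.} Assume that $p\ge n-1$.

\smallskip
Let $h\in\HH$ have finite energy, and let $Z(s)=s\,\alpha(s)$ be the mean of $h\cdot\omega$ over $S_s$. Then $Z(R)=R_*$ and $Z(r)\le r_*$. We have
\[
|Dh|^2\ge(\partial_sh\cdot\omega)^2+\frac{(\dv_Sh)^2}{n-1},\qquad|Dh|^2\ge(n-1)(J_Sh)^{\frac2{n-1}} .
\]
Apply Jensen's inequality to each bound. For the first we use \eqref{alpha}. For the second we use $p\ge n-1$ and Lemma \ref{iso}, noting that $U_s\supset B_{r_*}$. For almost every $s$ this gives
\begin{equation}\label{two}
\av{|Dh|^p}^{2/p}\ge\max\Big\{\dot Z^2+(n-1)\frac{Z^2}{s^2},\ (n-1)\frac{r_*^2}{s^2}\Big\}.
\end{equation}
Put $H(s)=\max\{r_*,\min_{[s,R]}Z\}$. This function is nondecreasing and absolutely continuous, with $H(r)=r_*$ and $H(R)=R_*$. At almost every $s$, either $H=r_*$ and $\dot H=0$, or $H\le Z$ and $\dot H\le|\dot Z|$. By \eqref{two},
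\[
\E_{\lambda,p}[H(s)\omega]\le\E_{\lambda,p}[h].
\]
Let $H_1$ be the affine function with the same end values. The profiles $(1-\varepsilon)H+\varepsilon H_1$ define radial homeomorphisms in $\HH$, and their energies tend to that of $H(s)\omega$ as $\varepsilon\to0$. So the two infima agree.

\medskip\noindent\textbf{Case 2.} Assume that $p<n-1$.

\smallskip
Every radial map in $\HH$ satisfies $|Dh|^p\ge\ell(s):=(n-1)^{p/2}(r_*/s)^p$. Let $g$ be an orientation-preserving M\"obius transformation of $S_1$ that is not an isometry. Its conformal factor $k$ is nonconstant, and $k^{n-1}$ has mean $1$. Hence $k^p$ has mean less than $1$.

Fix $s_0\in(r,R)$. Choose a smooth path of M\"obius transformations $g_s$ with $g_s=g$ for $s\le s_0$ and $g_R=\mathrm{id}$. Choose a smooth $H$ with $\dot H>0$, $H(R)=R_*$, and $H(s)=r_*+\varepsilon(s-r)$ for $s\le s_0$. Then $h=H(s)\,g_s(\omega)$ belongs to $\HH$, and
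\[
|Dh|^2=\varepsilon^2+(n-1)\,k^2H^2/s^2\qquad\text{on }A(r,s_0).
\]
For small $\varepsilon$ we therefore have $\av{|Dh|^p}<\ell(s)$ on $[r,s_0]$. Let $\lambda_0\ge0$ be a nonzero continuous function supported in $(r,s_0)$, and let $\lambda=\lambda_0+\eta$. If the constant $\eta>0$ is small enough, then
\[
\E_{\lambda,p}[h]<\int_\A\lambda(|x|)\,\ell(|x|)\,dx ,
\]
and the right side is a lower bound for the energy of every radial map. \qed

\begin{thebibliography}{99}
\bibitem{AIM} K. Astala, T. Iwaniec and G. Martin, \emph{Deformations of annuli with smallest mean distortion}, Arch. Ration. Mech. Anal. 195 (2010), 899--921.
\bibitem{Ba} J. M. Ball, \emph{Discontinuous equilibrium solutions and cavitation in nonlinear elasticity}, Philos. Trans. Roy. Soc. London Ser. A 306 (1982), 557--611.
\bibitem{BHMR} M. Barchiesi, D. Henao, C. Mora-Corral and R. Rodiac, \emph{Harmonic dipoles and the relaxation of the neo-Hookean energy in 3D elasticity}, arXiv:2102.12303.
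\bibitem{DLLM} B. Deng, J. Li, Y. Liu and X.-N. Ma, \emph{Global minimality and rigidity of the constraint map vortex}, arXiv:2608.24805.
\bibitem{HK} S. Hencl and P. Koskela, \emph{Lectures on mappings of finite distortion}, Lecture Notes in Math. 2096, Springer, 2014.
\bibitem{IOne} T. Iwaniec and J. Onninen, \emph{Neohookean deformations of annuli, existence, uniqueness and radial symmetry}, Math. Ann. 348 (2010), 35--55.
\bibitem{IOan} T. Iwaniec and J. Onninen, \emph{$n$-harmonic mappings between annuli: the art of integrating free Lagrangians}, Mem. Amer. Math. Soc. 218 (2012).
\bibitem{JS} R. D. James and S. J. Spector, \emph{The formation of filamentary voids in solids}, J. Mech. Phys. Solids 39 (1991), 783--813.
\bibitem{KZ} D. Kalaj and J.-F. Zhu, \emph{Neohookean deformations of annuli in the higher dimensional Euclidean space}, arXiv:1903.02291.
\bibitem{KOp} A. Koski and J. Onninen, \emph{Radial symmetry of $p$-harmonic minimizers}, Arch. Ration. Mech. Anal. 230 (2018), 321--342.
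\bibitem{KOw} A. Koski and J. Onninen, \emph{Radially symmetry of minimizers to the weighted Dirichlet energy}, arXiv:1904.08213.
\bibitem{MS} S. M\"uller and S. J. Spector, \emph{An existence theory for nonlinear elasticity that allows for cavitation}, Arch. Ration. Mech. Anal. 131 (1995), 1--66.
\bibitem{Si} J. Sivaloganathan, \emph{A field theory approach to stability of radial equilibria in nonlinear elasticity}, Math. Proc. Cambridge Philos. Soc. 99 (1986), 589--604.
\bibitem{SS1} J. Sivaloganathan and S. J. Spector, \emph{Necessary conditions for a minimum at a radial cavitating singularity in nonlinear elasticity}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 25 (2008), 201--213.
\bibitem{SS2} J. Sivaloganathan and S. J. Spector, \emph{Energy minimising properties of the radial cavitation solution in incompressible nonlinear elasticity}, J. Elasticity 93 (2008), 177--187.
\bibitem{SS3} J. Sivaloganathan and S. J. Spector, \emph{On the symmetry of energy-minimising deformations in nonlinear elasticity I: incompressible materials}, Arch. Ration. Mech. Anal. 196 (2010), 363--394.
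\bibitem{SS4} J. Sivaloganathan and S. J. Spector, \emph{On the symmetry of energy-minimising deformations in nonlinear elasticity II: compressible materials}, Arch. Ration. Mech. Anal. 196 (2010), 395--431.
\bibitem{St} C. A. Stuart, \emph{Radially symmetric cavitation for hyperelastic materials}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 2 (1985), 33--66.
\end{thebibliography}
\end{document}
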